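# Smooth isometric embedding in dimension n(n+3)/2, and locally in dimension n(n+1)/2+1

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $n\ge2$, $s=n(n+1)/2$, and smooth means $C^\infty$. For $u:M^n\to\mathbb R^q$ write $\mathcal D(u)=du\cdot du$. The isometric embedding equation $\mathcal D(u)=g$ has $s$ components, and a general metric needs $q\ge s$ even locally. The problem is how far above $s$ one must go.

### Previous results

I had no access to the literature. This account is from memory, and I know of no later improvement of these bounds.

- **Compact manifolds.** Nash [1] obtained $q=n(3n+11)/2$, Gromov and Rokhlin [2] obtained $s+3n+5$, and Gromov [3] obtained $s+2n+3$. The record is Günther's $\max\{s+2n,\ s+n+5\}$ [4]. For surfaces, Gromov [3] obtained $q=5$.
- **Local embeddings.** Analytic metrics embed locally in $\mathbb R^s$ (Janet, Cartan, Burstin). For arbitrary smooth metrics the known dimensions are $s+n$ (Greene, Gromov–Rokhlin) and $s+n-1$ (Poznyak for $n=2$, Gromov [3] in general). Smooth results in $\mathbb R^s$ need small $n$ and curvature hypotheses. Whether $s+1$ always suffices has been open for $n\ge3$. See [5] for Gromov's conjectures on these dimensions.

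### New results

**Theorem 1.** Every compact smooth Riemannian $n$-manifold has a smooth isometric embedding in $\mathbb R^{s+n}$. If $M$ is closed and $q\ge s+n$, every smooth $u_0:M\to\mathbb R^q$ with $\mathcal D(u_0)<g$ is a uniform limit of smooth isometric embeddings.

**Theorem 2.** Every point of a smooth Riemannian $n$-manifold has a neighbourhood with a smooth isometric embedding in $\mathbb R^{s+1}$.

Both improve the records for every $n\ge3$.

| $n$ | Global, before | Theorem 1 | Local, before | Theorem 2 |
|---|---|---|---|---|
| 3 | 14 | **9** | 8 | **7** |
| 4 | 19 | **14** | 13 | **11** |
| 10 | 75 | **65** | 64 | **56** |

Call a covector $\eta\ne0$ **regular** for an immersion if the second fundamental form $\mathrm{II}$ is injective on $S^2(\ker\eta)$. Call the immersion **regular** if each point has a regular covector. This is much weaker than Nash's freeness condition, which requires injectivity on all of $S^2TM$.

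**Theorem 3.** Let $M$ be compact, possibly with boundary, and let $u:M\to\mathbb R^q$ be a regular immersion with $q>s$. Then every metric in a $C^\infty$-neighbourhood of $\mathcal D(u)$ is induced by a smooth immersion in $\mathbb R^q$.

I do not claim that these dimensions are optimal for $n\ge3$. Theorem 2 is within one of the lower bound.

### Method and related work

Kurylev, Lassas and Uhlmann [6] construct sources for the Einstein equations that obey a conservation law depending on the unknown solution. They prescribe a *primary* source whose polarization satisfies the constraint at symbol level. A *secondary* source then adapts to restore the full constraint. It is found pointwise, by inverting a matrix of jets of the background scalar fields (their Condition A).

The construction here resembles theirs: the scalar fields correspond to the components of $u$, and the constraint to $\mathcal D(u)=g$. Condition A corresponds to regularity of the wave's covector. One spare dimension supplies a primary wave, and pointwise linear algebra supplies the secondary terms. Proposition 7(b) is the analogue of their microlocal linearization stability theorem.

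I use Nash's spirals and smoothing [1], Källén's absorption of errors into amplitudes [7], and Gromov's convex integration and removal of singularities [3]. The regularity condition goes back to Janet. Related high-order cancellations appear in work on $C^{1,\alpha}$ solutions by Cao–Hirsch–Inauen and Inauen–Lewicka. The proofs assume only standard facts: smoothing operators, Whitney's embedding theorem and Thom transversality.

## 2. Regular covectors

In §§2–5, $M$ is compact, possibly with boundary, and $q>s$. Let $\|\cdot\|_p$ be the $C^p$ norm in a fixed atlas, and let $J^pu$ be the $p$-jet. We write
$$f=O_\lambda(S)\quad\text{if}\quad \|f\|_p\le C_pS\lambda^p\ \text{ for all }p\ge0,$$
with constants independent of the asymptotic parameters.

Given an immersion $u$, split $z\in\mathbb R^q$ into tangential and normal parts $z^\top+z^\perp$. Define $B_\eta:\mathbb R^q\to S^2T_x^*M$ by
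$$B_\eta z=\eta\otimes X+X\otimes\eta-2z\cdot \mathrm{II},\qquad X=z\cdot du .$$
The forms $\eta\otimes X+X\otimes\eta$ are exactly those vanishing on $\ker\eta$. So $\eta$ is regular if and only if $B_\eta$ is onto. Equivalently,
$$P_x(\eta):=\det(B_\eta B_\eta^T)\ne0 .$$
Since $P_x$ is a polynomial of degree at most $2s$, the regular covectors at $x$ are dense as soon as one exists.

For regular $\eta$, let $F_\eta$ be the space of normal vectors orthogonal to $\mathrm{II}(S^2\ker\eta)$. It has dimension $q-s$. In coordinates $(x^1,\dots,x^{n-1},t)$, the covector $dt$ is regular exactly when the $s$ vectors
$$u_t,\quad u_\alpha,\quad u_{\alpha\beta}\qquad(1\le\alpha\le\beta<n)\tag{1}$$
are independent. Then $F_{dt}$ is their orthogonal complement.

The linearization of $\mathcal D$ is $(L_uy)_{jl}=u_j\cdot y_l+u_l\cdot y_j$. For a real phase $\psi$, a frequency $\mu$ and a complex amplitude $z$, put
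$$V_\psi z=e^{i\mu\psi}\big(z^\perp+(i\mu)^{-1}z^\top\big).$$
Differentiating $u_j\cdot z^\perp=0$ gives
$$L_uV_\psi z=e^{i\mu\psi}\big(B_{d\psi}z+(i\mu)^{-1}L_u(z^\top)\big).\tag{2}$$

## 3. Choosing phases

Let $\epsilon$ range over a subset of $(0,1)$ accumulating at $0$. A family $u_\epsilon$ is **$A$-regular** if, for small $\epsilon$:

- $\|u_\epsilon\|_p\le C_p\epsilon^{-A(p+1)}$ for all $p$;
- the least singular value of $du_\epsilon$ is everywhere at least $\epsilon^A$;
- at each point, the same lower bound holds for $\mathrm{II}|_{S^2\ker\eta}$ for some $\eta\neq0$.

A fixed regular immersion gives a $1$-regular constant family.

**Lemma 4.** Fix a metric $g$ and $A>0$. There are $c_0>0$ and an integer $A_1$, depending only on $M,g,q,A$, with the following property. Let $u=u_\epsilon$ be $A$-regular, let $\epsilon$ be small, and put $\Lambda=\epsilon^{-A_1}$.

There is a finite list of local coordinate functions $t_j$ and smooth linear functionals $\ell_j$ on symmetric forms, independent of $\epsilon$. There are also cutoffs $\chi_j$ in the corresponding charts, and positive constant multiples $\phi_j$ of $t_j$, such that the following hold.

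**(i)** Every symmetric form $h$ equals $\sum_j\chi_j^2\ell_j(h)\,dt_j^2$. The $\ell_j(h)$ have a fixed positive lower bound when $\|h-g\|_0\le2c_0$.

**(ii)** Suppose $\|w-u\|_2\le\Lambda^{-1}$. Then $w$ is a regular immersion. The phases $\psi=\phi_j,\,2\phi_j$ have $d\psi$ regular for $w$ on $\operatorname{supp}\chi_j$. So do $\psi=\phi_j\pm\phi_l$, for $j>l$, on $\operatorname{supp}\chi_j\cap\operatorname{supp}\chi_l$.

**(iii)** Suppose also that $\lambda\ge\Lambda$ and $J^2(w-u)=O_\lambda(\Lambda^{-1})$. Near these sets there are, for $w$, right inverses $B_\psi^+$ of $B_{d\psi}$ and real fields $\zeta_j$ with
$$B_{d\phi_j}\zeta_j=0,\qquad |\zeta_j^\perp|^2d\phi_j^2=2\,dt_j^2 .$$
On the respective sets, $\chi_j$, $d\psi$, $dw$, the tangential projection, $B_\psi^+$ and $\zeta_j$ are $O_\lambda(\Lambda)$.

*Proof.* Work in coordinates near $x_0$. Call constant covectors $\eta_1,\dots,\eta_s$ a *positive basis* if their squares form a basis in which $g(x_0)$ has positive coefficients. Positive bases form an open set. It is nonempty: take any basis of squares, and apply a linear map sending their sum to $g(x_0)$.

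Each nonzero polynomial is therefore nonzero on all members of some positive basis. By compactness of the unit sphere of polynomials of degree at most $2s$, finitely many positive bases suffice to give
$$\max_{\text{bases}}\ \min_j|P(\eta_j)|\ge c\|P\|\tag{3}$$
for all such $P$. These bases remain positive near $x_0$. Cover $M$ by finitely many such charts, with cutoffs $\varrho$ satisfying $\sum\varrho^2=1$.

Below, $A'$ denotes varying exponents depending only on $M,g,q,A$. Call a quantity *tempered* if its derivatives of order $p$ are bounded by $C_p\epsilon^{-A'(p+1)}$. Temperedness is preserved by sums, products and derivatives. It is also preserved by real powers of quantities that are at least $\epsilon^{A'}$.

For a standard basis vector $e$ of $\mathbb R^q$, put
$$Z_{\eta,e}=P_x(\eta)e-B_\eta^T\operatorname{adj}(B_\eta B_\eta^T)B_\eta e .$$
This is tempered. For regular $\eta$ it equals $P_x(\eta)$ times the orthogonal projection of $e$ onto $\ker B_\eta\ne0$. For our finitely many $\eta$, elements of that kernel satisfy $|z^\top|\le\epsilon^{-A'}|z^\perp|$.

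Let $\beta$ denote a choice of a chart, one of its bases, and standard vectors $e_1,\dots,e_s$ (repetitions allowed). Set
$$G_\beta=\prod_jP_x(\eta_j)\,|Z_{\eta_j,e_j}^\perp|^2 .$$
By $A$-regularity, $\|P_x\|\ge\epsilon^{A'}$. So by (3), at each point of a chart some $G_\beta$ is at least $\epsilon^{A'}$.

Take a smooth function $\vartheta$ equal to $0$ below $1/2$ and to $1$ above $1$. Normalize the functions $\varrho\,\vartheta(\epsilon^{-A'}G_\beta)$ so that their squares sum to $1$. List the pairs ($\beta$, member of its basis) by a single index $j$. Let $dt_j$ be that member, $\ell_j$ its coefficient functional, and $\chi_j$ the normalized cutoff of $\beta$. This gives (i), with tempered cutoffs.

On $\operatorname{supp}\chi_j$, both $P_x(dt_j)$ and the chosen $|Z^\perp|$ are at least $\epsilon^{A'}$. For large $A_2$, half of these bounds survives changes of size $O(\epsilon^{A_2})$ in the covector and the 2-jet. Put $\phi_j=\epsilon^{-jA_2}t_j$. Each listed $d\psi$ is then a multiple of $dt_j+O(\epsilon^{A_2})$, which gives (ii).

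Take $B^+=B^T(BB^T)^{-1}$. Since $B_{c\eta}(z^\perp+c^{-1}z^\top)=B_\eta z$, rescaling and normalizing $Z$ gives $\zeta_j$. Every object in (iii) is a tempered function of $(x,J^2(w-u))$. Choose $A_1$ so large that their derivatives of order $p$ are at most $C_p\Lambda^{p+1}$. The chain rule gives (iii). ∎

## 4. One correction step

We allow a small perturbation of $\mathcal D$, which is needed in §6.

**Lemma 5.** In the setting of Lemma 4, fix integers $r\ge2$ and $m$. Suppose
$$\lambda\ge\Lambda^{1000},\qquad \lambda^{-m}\le\delta\le\lambda^{-100r}.$$
Let $w$ satisfy the hypotheses of (ii) and (iii). Let $h=O_\lambda(1)$ with $\|h-g\|_0\le c_0$. Let
$$\mathcal P(w)=\mathcal D(w)+E(x,J^rw),$$
where $E$ is smooth. If $E\ne0$, assume that $J^rw=O_\lambda(1)$, and that the derivatives of $E$ of each order $p$ are at most $C_p\lambda^{-100r}$ within distance $\lambda^{-1}$ of $J^rw$.

Put $\lambda'=\lambda^{11/10}$. For large $\lambda$ there is $y=O_{\lambda'}(\delta^{1/2})$ with
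$$\mathcal P(w+y)=\mathcal P(w)+\delta h+O_{\lambda'}(\delta^{4/3}).$$
The constants and the threshold for $\lambda$ depend only on $m$, $r$ and the constants in the hypotheses.

*Proof.* Put $\mu=\lambda^{21/20}$ and $\rho=\lambda^{-1/40}$. Then $\mu\Lambda\le\lambda'$ and $\Lambda^{25}\lambda/\mu\le\rho$. Fix $N=N(m)$ with $\Lambda^{25}\rho^N\le\delta^2$. Let $\mathcal L$ and $\mathcal Q$ be the linear and quadratic Taylor terms of $\mathcal P$ at $w$.

*Solving at one phase.* Let $\psi$ be a phase from (ii), and let $z$ be supported in the corresponding set. By (2),
$$\mathcal LV_\psi z=e^{i\mu\psi}(B_{d\psi}+R_\psi)z .$$
Here $R_\psi$ is a differential operator taking $O_\lambda(S)$ to $O_\lambda(\Lambda^2\lambda\mu^{-1}S)$. The contribution of $E$ is $O_\lambda(\lambda^{-100r}(\mu\Lambda)^r\Lambda S)$, which is smaller. Define
$$H_\psi=B_\psi^+\sum_{p=0}^{N-1}(-R_\psi B_\psi^+)^p .$$
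It preserves supports, takes $O_\lambda(S)$ to $O_\lambda(\Lambda S)$, and satisfies
$$(B_{d\psi}+R_\psi)H_\psi=I-(-R_\psi B_\psi^+)^N.\tag{4}$$
The last term gains a factor $\rho^N$.

*Primary waves.* For real functions $b_j=O_\lambda(1)$, put
$$z_j=(I-H_{\phi_j}R_{\phi_j})(\chi_jb_j\zeta_j),\qquad v=\delta^{1/2}\mu^{-1}\sum_j\operatorname{Re}V_{\phi_j}z_j .$$
Then $v=O_{\lambda'}(\delta^{1/2})$, and (4) gives $\mathcal Lv=O_{\lambda'}(\delta^2)$. Moreover,
$$\mu^{-1}e^{-i\mu\phi_j}\,d(V_{\phi_j}z_j)=i\chi_jb_j\zeta_j^\perp\,d\phi_j+O_\lambda(\Lambda^7\lambda/\mu).$$
Multiplying out gives
$$\delta^{-1}\mathcal Q(v,v)=\sum_j\chi_j^2b_j^2\,dt_j^2+\mathcal R(b,b)+\sum_\psi\operatorname{Re}(e^{i\mu\psi}f_\psi).\tag{5}$$
The last sum runs over $2\phi_j$ and $\phi_j\pm\phi_l$ with $j>l$. Each $f_\psi=O_\lambda(\Lambda^8)$ is supported in the set assigned to $\psi$ in (ii). The real bilinear differential operator $\mathcal R$ takes inputs $O_\lambda(S)$ and $O_\lambda(S')$ to $O_\lambda(\rho SS')$. These bounds include the contribution of $E$, whose amplitudes are $O_\lambda(\lambda^{-100r}(\mu\Lambda)^{2r}\Lambda^6)$.

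*Choosing the amplitudes.* Write $b(h)_j=\sqrt{\ell_j(h)}$, and iterate
$$h_0=h,\qquad h_{p+1}=h-\mathcal R(b(h_p),b(h_p)).$$
For large $\lambda$, the forms $h_0,\dots,h_{N+1}$ stay within $2c_0$ of $g$. Induction gives $h_{p+1}-h_p=O_\lambda(\rho^{p+1})$. Choose $b=b(h_N)$. By (i), the first two terms on the right of (5) sum to
$$h+h_N-h_{N+1}=h+O_\lambda(\delta^2).$$

*Secondary waves.* Put
$$v'=-\delta\sum_\psi\operatorname{Re}V_\psi H_\psi f_\psi=O_{\lambda'}(\delta\Lambda^{10}).$$
By (4), $\mathcal Lv'$ cancels the oscillating part of $\mathcal Q(v,v)$ up to $O_{\lambda'}(\delta^2)$.

Take $y=v+v'$. The remaining terms are $2\mathcal Q(v,v')$, $\mathcal Q(v',v')$ and the cubic Taylor remainder of $E$. Each is $O_{\lambda'}(\delta^{3/2}\lambda^{4r})$. Since $\lambda^{4r}\le\delta^{-1/25}$, each is $O_{\lambda'}(\delta^{4/3})$. ∎

The error is raised to the power $4/3$, while the frequency is raised only to the power $11/10$. This gap gives convergence in $C^\infty$.

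## 5. Exact solutions and the local theorem

**Proposition 6.** Given $M,g,q,A$, there is $N_0$ with the following property. Let $u_\epsilon$ be $A$-regular. Let $g_\epsilon$ be bounded in every $C^p$ and converge to $g$. Suppose
$$\|g_\epsilon-\mathcal D(u_\epsilon)\|_0=O(\epsilon^{N_0}).$$
Then for small $\epsilon$ there are smooth regular immersions $u'_\epsilon$ with $\mathcal D(u'_\epsilon)=g_\epsilon$ and $\|u'_\epsilon-u_\epsilon\|_2\to0$.

*Proof.* Write $u=u_\epsilon$ and use Lemma 4. Take standard smoothing operators $T_\kappa$, satisfying
$$\|T_\kappa f\|_{p+l}\le C\kappa^l\|f\|_p,\qquad \|f-T_\kappa f\|_p\le C\kappa^{-l}\|f\|_{p+l}.$$
For an integer $m\ge300$ and $\lambda\ge\Lambda^{1000}$, put $\delta=\lambda^{-m}$. Say that $w$ is in *state* $(m,\lambda)$ if
$$\|w-u\|_{40m+2}\le\lambda^{40m},\qquad \|g_\epsilon-\mathcal D(w)-\delta g\|_0\le\tfrac12c_0\delta .$$

**Claim.** There is a threshold $\lambda_*(m)$, independent of $\epsilon$, with the following property. Suppose $w$ is in state $(m,\lambda)$, with $\lambda\ge\lambda_*(m)$ and $\|w-u\|_2\le\frac12\Lambda^{-1}$. Then for either choice of $m_+\in\{m,m+1\}$ there is $w_+$ in state $(m_+,\lambda^{6/5})$ with
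$$\|w_+-w\|_{\lfloor m/4\rfloor}\le\lambda^{-1}.\tag{6}$$

To prove this, put
$$\kappa=\lambda^{21/20},\quad \delta_+=\lambda^{-6m_+/5},\quad \tilde w=u+T_\kappa(w-u),\quad e=g_\epsilon-\mathcal D(w).$$
Note that $(\lambda/\kappa)^{40m}=\delta^2$. Lemma 4(iii) gives $du=O_\Lambda(\Lambda)$, so the product estimate gives $\|e\|_{40m}\le C\Lambda\lambda^{40m}$. Hence
$$\|\tilde w-w\|_p\le C\kappa^{p-2}\delta^2\qquad(2\le p\le40m+2),$$
$$\|\mathcal D(\tilde w)-\mathcal D(w)\|_0+\|T_\kappa e-e\|_0\le C\Lambda\delta^2 .$$
Also $J^2(\tilde w-u)=O_\kappa(\Lambda^{-1})$. The form $h=\delta^{-1}(T_\kappa e-\delta_+g)$ is $O_\kappa(1)$, and it lies within $c_0$ of $g$ for large $\lambda$.

Apply Lemma 5 to $\tilde w$ and $h$ at frequency $\kappa$, with $E=0$ and $r=2$. For $w_+=\tilde w+y$ we get
$$\|g_\epsilon-\mathcal D(w_+)-\delta_+g\|_0\le C\delta^{4/3}=o(\delta_+),$$
because $\frac65(m+1)<\frac43m$. The new frequency is $\kappa^{11/10}=\lambda^{231/200}$, and $231/200<6/5$. So for large $\lambda$,
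$$\|w_+-u\|_{40m_++2}\le C\lambda^{\frac{231}{200}(40m_++2)}\le(\lambda^{6/5})^{40m_+}.$$
Finally, $\|y\|_p\le C\lambda^{-m/2+231p/200}$ gives (6). This proves the claim.

Start with $m_0=300$, $\lambda_0=\Lambda^{1000}$, $\delta_0=\lambda_0^{-300}$ and $w_0=(1-\delta_0)^{1/2}u$. Then
$$g_\epsilon-\mathcal D(w_0)-\delta_0g=(1-\delta_0)(g_\epsilon-\mathcal D(u))+\delta_0(g_\epsilon-g).$$
With $N_0=300000A_1+1$ and $\epsilon$ small, $w_0$ is in state $(m_0,\lambda_0)$ and $\lambda_0\ge\lambda_*(m_0)$.

Iterate the claim, raising $m$ by one whenever the next $\lambda$ is at least $\lambda_*(m+1)$. By (6), all iterates stay within $3/\lambda_0<\frac12\Lambda^{-1}$ of $u$ in $C^2$, so the iteration never stops. Since $\lambda\to\infty$, also $m\to\infty$. Thus (6) gives convergence in every $C^p$. The limit induces $g_\epsilon$, and it is regular by Lemma 4(ii). ∎

**Proof of Theorem 3.** Let $g_j\to g=\mathcal D(u)$ in $C^\infty$. Choose distinct $\epsilon_j\to0$ with $\|g_j-g\|_0\le\epsilon_j^{N_0}$. Proposition 6, applied to the constant family $u$, realizes $g_j$ for all large $j$. The $C^\infty$ topology is metrizable, so the theorem follows. ∎

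**Proof of Theorem 2.** For a unit vector $e\in\mathbb R^p$, the map
$$y\mapsto\big(y+(\sin(e\cdot y)-e\cdot y)e,\ \ 1-\cos(e\cdot y)\big)$$
is an isometric immersion $\mathbb R^p\to\mathbb R^{p+1}$. It equals $(y,\frac12(e\cdot y)^2)+O(|y|^3)$.

Choose unit vectors $e_1,\dots,e_{s-n}\in\mathbb R^{n-1}$ whose squares form a basis of $S^2\mathbb R^{n-1}$. Composing the corresponding maps gives an isometric immersion of flat $\mathbb R^n$ in $\mathbb R^s\subset\mathbb R^{s+1}$, of the form
$$u(x)=\big(x,\tfrac12(e_1\cdot x)^2,\dots,\tfrac12(e_{s-n}\cdot x)^2\big)+O(|x|^3).$$
The covector $dx^n$ is regular at $0$, hence on a small closed ball $\bar B$.

Given $g$, choose coordinates in which $g(0)$ is Euclidean. The metrics with coefficients $g_{jl}(\tau x)$ converge smoothly on $\bar B$ to $\mathcal D(u)$ as $\tau\to0$. By Theorem 3, for small $\tau$ they are induced by smooth maps $u_\tau:\bar B\to\mathbb R^{s+1}$. Then $x\mapsto\tau u_\tau(x/\tau)$ induces $g$ and is an embedding near $0$. ∎

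## 6. Prescribed waves with exact metric

From now on $M$ is closed, and $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Proposition 7.** Let $u:M\to\mathbb R^q$ be a regular embedding, with $q>s$. Let $O$ be a chart with coordinates $(x^1,\dots,x^{n-1},t)$ on which $dt$ is regular. Write $F=F_{dt}$.

**(a)** Suppose $F$ has orthonormal sections $\nu_1,\nu_2$, and let $a\in C_c^\infty(O)$. Then $u$ is a uniform limit of regular embeddings inducing exactly $\mathcal D(u)+a^2dt^2$.

**(b)** Let $f(x,\theta)\in F_x$ be smooth, compactly supported in $O\times\mathbb T$, and of mean zero in $\theta$. Then there are regular embeddings $u_\epsilon$ with $\mathcal D(u_\epsilon)=\mathcal D(u)$ and, uniformly on $M$,
$$J^2u_\epsilon=J^2u+f(x,t/\epsilon)\,dt^2+o(1).$$
The added term changes only the second-order part of the jet.

*Proof.* In case (a) put $W_1=a(\nu_1\cos\theta+\nu_2\sin\theta)$ and $W_2=0$. In case (b) put $a=0$ and $W_1=0$, and let $W_2$ be the mean-zero solution of $\partial_\theta^2W_2=f$. Let $K\subset O$ be a compact set containing their supports in $x$.

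Put $g_0=\mathcal D(u)$ and $g=g_0+a^2dt^2$. Let $N\ge3$ be at least the exponent $N_0$ of Proposition 6 for $g$ and $A=1$.

*Step 1: secondary terms.* For $v$ that is $C^2$-close to $u$, define $W_1[v]$ and $W_2[v]$ by projecting the data onto the bundle $F[v]$. In case (a), also orthonormalize the projected $\nu_1,\nu_2$. We seek
$$U=v+\sum_{j=1}^N\epsilon^jU_j(x,\theta),\qquad U_j=W_j[v]+Y_j,$$
where $W_j=0$ for $j>2$, $Y_1=0$, and $Y_j\perp F[v]$.

Setting $\theta=t/\epsilon$ replaces $\partial_t$ by $\partial_t+\epsilon^{-1}\partial_\theta$. Let $G$ be the resulting induced metric, a polynomial in $\epsilon$. Its constant coefficient is $\mathcal D(v)+a^2dt^2$. The coefficient of $\epsilon$ in $G_{\alpha\beta}$ is $-2v_{\alpha\beta}\cdot W_1[v]=0$.

For $j\ge2$, the unknown $Y_j$ first appears in the following coefficients:
$$\begin{aligned}
[\epsilon^{j-1}]\,G_{\alpha t}&=\partial_\theta(v_\alpha\cdot Y_j)+\cdots,\\
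[\epsilon^{j-1}]\,G_{tt}&=2\partial_\theta(v_t\cdot Y_j)+\cdots,\\
[\epsilon^{j}]\,G_{\alpha\beta}&=\partial_\alpha(v_\beta\cdot Y_j)+\partial_\beta(v_\alpha\cdot Y_j)-2v_{\alpha\beta}\cdot Y_j+\cdots .
\end{aligned}$$
The dots are terms already known. The second line uses $\partial_\theta U_1\perp\partial_\theta Y_j$.

Choose mean-zero functions $v_\alpha\cdot Y_j$ and $v_t\cdot Y_j$ that make the first two lines independent of $\theta$. Then choose mean-zero $v_{\alpha\beta}\cdot Y_j$ to do the same for the third. The vectors (1) for $v$ form a basis of $F[v]^\perp$, so this determines $Y_j$.

Each $U_j$ is a smooth function of $x$, $\theta$ and a finite jet of $v$, and it vanishes for $x\notin K$. In case (b), $Y_2=0$. Let $r$ exceed the orders of all these jets by at least $2$. With $\theta=t/\epsilon$ we obtain
$$\mathcal D(U)=\mathcal P(v)+a^2dt^2+O(\epsilon^N)\ \text{ in }C^0,\qquad \mathcal P(v)=\mathcal D(v)+\epsilon E_\epsilon(x,J^rv),\tag{7}$$
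uniformly for $v$ near $u$ in $C^r$. Here $E_\epsilon$ is a polynomial in $\epsilon$ with smooth coefficients independent of $\theta$.

*Step 2: adapting the background.* Apply Lemma 4 to the constant family $u$ and the metric $g_0$. Freeze its parameter at one small value, so that $\Lambda$ is a constant. Put
$$\delta_j=\epsilon^{\frac12(5/4)^j},\qquad \lambda_j=\epsilon^{-\gamma(11/10)^j}.$$
Fix $l$ with $\delta_l\le\epsilon^N$. Then fix $\gamma>0$ so small that $\delta_0\le\lambda_l^{-100r}$.

For small $\epsilon$ we construct $v_0,\dots,v_l$ with
$$v_j-u=O_{\lambda_j}(\epsilon^{1/4}),\qquad g_0-\mathcal P(v_j)=\delta_j\big(g_0+O_{\lambda_j}(\epsilon^{1/24})\big).\tag{8}$$
The map $v_0=(1-\delta_0)^{1/2}u$ satisfies (8). Given $v_j$, we have $J^r(v_j-u)=O_{\lambda_j}(\epsilon^{1/5})$ and $\epsilon\le\lambda_j^{-100r}$. So Lemma 5 applies, for a large fixed $m$, with $\delta=\delta_j$ and
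$$h=\delta_j^{-1}\big(g_0-\mathcal P(v_j)-\delta_{j+1}g_0\big).$$
It yields $v_{j+1}$ satisfying (8), because $\delta_j^{4/3}/\delta_{j+1}\le\epsilon^{1/24}$.

*Step 3: making the metric exact.* Let $U_\epsilon$ be the map $U$ built from $v=v_l$. By (7) and (8), $\|\mathcal D(U_\epsilon)-g\|_0=O(\epsilon^N)$. Also $v_l\to u$ in $C^r$, and $\|U_\epsilon\|_p\le C_p\epsilon^{-p}$.

On $K$, the vectors (1) for $U_\epsilon$ are, up to $o(1)$,
$$u_t+\partial_\theta W_1,\qquad u_\alpha,\qquad u_{\alpha\beta}.$$
They are bounded, and projecting onto $F^\perp$ shows that they are uniformly independent. Off $K$ we have $U_\epsilon=v_l$. Hence $U_\epsilon$ is $1$-regular, whatever $N$ is.

Proposition 6 gives regular immersions $u_\epsilon$ inducing $g$, with $\|u_\epsilon-U_\epsilon\|_2\to0$. In case (b), the jet formula follows from $U_1=0$ and $U_2=W_2[v_l]$.

In both cases $u_\epsilon\to u$ uniformly, and $du_\epsilon=du+\partial_\theta W_1\,dt+o(1)$ with $W_1$ normal to $u$. Let $\pi$ project a tubular neighbourhood of $u(M)$ onto $M$. Then $\pi\circ u_\epsilon\to\mathrm{id}$ in $C^1$, so $u_\epsilon$ is an embedding for small $\epsilon$. ∎

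## 7. General position without changing the metric

To use Proposition 7(a) repeatedly, we must make each new direction regular while keeping the metric fixed.

**Lemma 8.** Let $k\ge2$. There is a constant $C_k$ with the following property. Let $X$ be a compact subset of a chart $O$, let $D\subset\mathbb R^k$ be a closed ball about $0$, and let $C_k|c|$ be less than its radius. Let $\Theta:X\times D\to\mathbb R^p$ be continuous and injective in the second variable, with $\Theta(x,c)\ne0$ on $X$.

Then there is $f\in C_c^\infty(O\times\mathbb T,\mathbb R^k)$, of mean zero in $\theta$, with $|f|\le C_k|c|$ and $\Theta(x,f(x,\theta))\ne0$ on $X\times\mathbb T$.

*Proof.* If $c=0$, take $f=0$. Otherwise, note that the zero set of $\Theta$ is the graph of a continuous function $y$ on a compact set $Y\subset X$, with $y\ne c$ everywhere.

On $Y$ put $e=(y-c)/|y-c|$. Let $e_1',\dots,e_k'$ be the projections of the standard basis onto $e^\perp$, so that $\sum|e_j'|^2=k-1$. Define
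$$v_j=|c|\,e_j'-\frac{(c\cdot e)|e_j'|^2}{k-1}\,e\quad(1\le j\le k),\qquad v_0=-c-\sum_{j\ge1}v_j .$$
Then $v_0\perp e$, and no $v_j$ is a nonzero multiple of $e$.

Choose smooth functions $\rho_0,\dots,\rho_k$ on $\mathbb T$ with disjoint supports and mean $1$. The function $f=c+\sum_j\rho_j(\theta)v_j$ has mean zero and size $O(|c|)$. It never equals $y$, since $f-c$ is always a multiple of a single $v_j$.

Extend $f$ continuously from $Y\times\mathbb T$, approximate it smoothly, subtract the mean, and multiply by a cutoff equal to $1$ on $X$. By compactness, a close enough approximation still avoids $y$. ∎

**Proposition 9.** Let $k=q-s\ge n$, and let $u$ be a regular embedding. Let $\omega$ be a nowhere-zero 1-form near a compact set $K$. Then $u$ is a $C^2$ limit of regular embeddings with the same induced metric for which $\omega$ is regular on $K$.

*Proof.* For a 2-jet $\xi$ of an immersion, let $Z_0\subset Z_1$ be the kernels of $\mathrm{II}$ on $S^2\ker\omega$ and on $S^2TM$. Put
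$$d(\xi)=\begin{cases}\dim Z_0+\dim Z_1,&Z_0\ne0,\\0,&Z_0=0.\end{cases}$$
This function is upper semicontinuous. Suppose $d_*=\max_Kd(J^2u)>0$. It suffices to lower this maximum by an arbitrarily $C^2$-small isometric perturbation.

**Claim.** Each $x_0\in K$ with $d(J^2u(x_0))=d_*$ has a compact neighbourhood $X$ with the following property. Every smooth $w$ sufficiently $C^2$-close to $u$ has arbitrarily $C^2$-small isometric perturbations with $d<d_*$ on $X$.

Given the claim, cover the compact set $\{x\in K:d=d_*\}$ by the interiors of finitely many such $X$, and treat them in turn. The condition $d<d_*$ on a compact set is $C^2$-open. So small enough perturbations preserve it on the sets already treated and on the rest of $K$. It remains to prove the claim.

*Step 1: equations for the bad jets.* Work at $\xi_0=J^2u(x_0)$. Let $C_0\supset C_1$ be the orthogonal complements, in the normal space, of $\mathrm{II}(S^2\ker\omega)$ and $\mathrm{II}(S^2TM)$. Let $\pi_0,\pi_1$ be the projections onto them.

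In local trivializations, the Schur complements of these two linear maps define, near $\xi_0$, a smooth map
$$\Phi(\xi)\in\operatorname{Hom}(Z_0,C_0)\oplus\operatorname{Hom}(Z_1,C_1),\qquad\Phi(\xi_0)=0.$$
If $\Phi(\xi)\ne0$, one of the two ranks has increased, so $d(\xi)<d_*$. For normal $f$, the derivative of $\Phi$ at $\xi_0$ in the direction $f\eta^2$ is
$$D_\eta f=\big(\eta^2|_{Z_0}\otimes\pi_0f,\ \ \eta^2|_{Z_1}\otimes\pi_1f\big).$$

Let $\Omega$ be the nonempty open set of regular covectors $\eta$ close to $\omega(x_0)$ with $\eta^2|_{Z_0}\ne0$. Then $\pi_0$, and hence $D_\eta$, is injective on $F_\eta$.

Indeed, suppose $f\in F_\eta$ and $\pi_0f=0$. Then $f=\mathrm{II}(\sigma)$ with $\sigma\in S^2\ker\omega$ and $|\sigma|\le C|f|$. Choose $\sigma'\in S^2\ker\eta$ with $|\sigma-\sigma'|\le C|\eta-\omega||f|$. Then
$$|f|^2=f\cdot \mathrm{II}(\sigma-\sigma')\le C|\eta-\omega||f|^2,$$
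so $f=0$.

*Step 2: the $k$-dimensional space $D_\eta F_\eta$ is not constant on $\Omega$.*

Suppose first that $\dim Z_1\ge2$. The normal space has dimension at least $s$, so $C_1\ne0$. Since $C_1\subset F_\eta$, the projection of $D_\eta F_\eta$ to the second summand is $\eta^2|_{Z_1}\otimes C_1$. The squares $\eta^2$, for $\eta\in\Omega$, span all symmetric forms. So this projection is not constant.

Otherwise $Z_0=Z_1=\mathbb R\sigma_0$ and $\dim C_0=k+1$. If $D_\eta F_\eta$ were constant, so would be $\pi_0F_\eta$. Some nonzero $z\in C_0$ would then be orthogonal to every $F_\eta$. Thus $z\in \mathrm{II}(S^2\ker\eta)$ for all $\eta\in\Omega$.

Fix $\tau$ with $\mathrm{II}(\tau)=z$. For each $\eta\in\Omega$ there is then a scalar $b(\eta)$ with
$$(\tau-b(\eta)\sigma_0)\eta=0 .$$
Necessarily $b=\tau(\eta,\eta)/\sigma_0(\eta,\eta)$, and the displayed equation says that the gradient of this quotient vanishes. So $b$ is locally constant. Hence $\tau-b\sigma_0$ annihilates an open set of covectors and is zero. This gives $z=0$, a contradiction.

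We may therefore choose $\eta_1,\eta_2\in\Omega$ such that $D_{\eta_1}F_{\eta_1}+D_{\eta_2}F_{\eta_2}$ has dimension $p\ge k+1>n$. Replace $\Phi$ by its projection onto this sum, identified with $\mathbb R^p$.

*Step 3: two oscillations.* Choose functions $t_1,t_2$ with $dt_j(x_0)=\eta_j$. For jets $\xi$ near $\xi_0$, choose smoothly varying isometries $I_j(\xi):\mathbb R^k\to F_{dt_j}(\xi)$. Put
$$\mathcal A_j(\xi,c)=\xi+(I_j(\xi)c)\,dt_j^2,\qquad \Psi(\xi,c_1,c_2)=\Phi\big(\mathcal A_2(\mathcal A_1(\xi,c_1),c_2)\big).$$
Near $(\xi_0,0,0)$, the map $\Psi$ is a submersion in $(c_1,c_2)$ and is injective in each $c_j$ separately. Choose $X$, and the $C^2$-neighbourhood of $u$, small enough for these properties to hold near $X$.

Given $w$, the zero set of $(x,c_1,c_2)\mapsto\Psi(J^2w(x),c_1,c_2)$ has dimension $n+2k-p<2k$. So there are arbitrarily small $c_1,c_2$ with $\Psi(J^2w,c_1,c_2)\ne0$ on $X$.

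Apply Lemma 8 to $\Psi(J^2w,\,\cdot\,,c_2)$ at $c_1$. Realize the resulting loop $I_1f$ by Proposition 7(b), with phase $t_1$. Since $\Psi(\mathcal A_1(\xi,f),0,c_2)=\Psi(\xi,f,c_2)$, this gives an isometric perturbation $w_1$ with
$$\Psi(J^2w_1,0,c_2)\ne0\quad\text{on }X.$$
Repeat with $\Psi(J^2w_1,0,\,\cdot\,)$ at $c_2$, with phase $t_2$. This gives an isometric perturbation $w_2$ with $\Phi(J^2w_2)\ne0$ on $X$.

Finally, $\|w_2-w\|_2\le C(|c_1|+|c_2|)+o(1)$, which is arbitrarily small. This proves the claim. ∎

## 8. Proof of Theorem 1

A compact Riemannian manifold with boundary is a domain in a closed one. So assume $M$ is closed, $q\ge s+n$ and $\mathcal D(u_0)<g$. A constant map $u_0$ is allowed.

Cover $M$ by finitely many compact coordinate balls. In each, the 2-jets for which the vectors (1) are dependent form a finite union of submanifolds of codimension at least $q-s+1>n$. Also $q\ge2n+1$. By Thom transversality and Whitney's theorem, an arbitrarily small perturbation of $u_0$ is a regular embedding $u$ with $\mathcal D(u)<g$.

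Apply the positive bases from the proof of Lemma 4 to the metric $g-\mathcal D(u)$. With cutoffs satisfying $\sum\varrho^2=1$, this gives Nash's finite decomposition
$$g-\mathcal D(u)=\sum_{j=1}^L a_j^2\,dt_j^2 .$$
Here $a_j\in C_c^\infty(O_j)$, each $O_j$ is a coordinate ball, and $t_j$ is a linear coordinate defined near $\bar O_j$.

For $j=1,\dots,L$, do the following.

1. Use Proposition 9 to make $dt_j$ regular on $\bar O_j$ without changing the induced metric.
2. Use Proposition 7(a) to add exactly $a_j^2dt_j^2$ to the metric. The required sections exist because $F_{dt_j}$ is a bundle of rank $q-s\ge2$ over a ball.

Each operation produces a smooth regular embedding, arbitrarily close to the previous one in $C^0$. After $L$ rounds the induced metric is $g$. ∎

## References

1. J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954); *The imbedding problem for Riemannian manifolds*, Ann. of Math. 63 (1956).
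2. M. Gromov and V. Rokhlin, *Embeddings and immersions in Riemannian geometry*, Russian Math. Surveys 25 (1970).
3. M. Gromov, *Partial Differential Relations*, Springer, 1986.
4. M. Günther, *Zum Einbettungssatz von J. Nash*, Math. Nachr. 144 (1989); *Isometric embeddings of Riemannian manifolds*, Proc. ICM Kyoto, 1990.
5. M. Gromov, *Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems*, Bull. Amer. Math. Soc. 54 (2017).
6. Y. Kurylev, M. Lassas and G. Uhlmann, *Linearization stability results and active measurements for the Einstein-scalar field equations*, arXiv:1405.3384.
7. A. Källén, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16 (1978).
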